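# $p$-adic nowhere density of Hecke orbits on orthogonal and unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke orbit of a subvariety of positive codimension is nowhere dense in the $\mathbb C_p$-points of a Shimura variety of Hodge type attached to a quadratic space of signature $(n,2)$, $n\ge3$, or to a hermitian space of signature $(n,1)$. There is no restriction on the prime, the level, the subvariety or the reduction type. This settles Fu's nowhere density conjecture for these two families.

## 1. Introduction

The Hecke orbit of a single complex point of a Shimura variety is dense. In the $p$-adic topology one expects the opposite behaviour, even for the orbit of a hypersurface, although such an orbit is an infinite union of subvarieties of unbounded degree.

Let $(G,\mathcal D)$ be a Shimura datum of Hodge type, with Hodge cocharacter $\mu$. Let $S$ be its Shimura variety at some level, base changed to $\mathbb C_p$. For a closed subvariety $Z\subset S$, let $\mathrm{HO}(Z)\subset S(\mathbb C_p)$ be the union of the images of $Z$ under all Hecke correspondences from $G(\mathbb A_f)$.

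**Conjecture 1.1** ([Fu1, Conj. 1.3], [Fu2, §1]). *If $\dim Z<\dim S$, then $\mathrm{HO}(Z)$ is nowhere dense in $S(\mathbb C_p)$.*

We prove the conjecture for two classical families.

**Theorem 1.2** (§6.3). *Suppose that the adjoint datum of $(G,\mathcal D)$ is attached to one of the following.*

1. *A quadratic space over a totally real field, of signature $(n,2)$ with $n\ge3$ at one real place and definite at the others.*
2. *A hermitian space over a CM field, of signature $(n,1)$ at one place and definite at the others.*

*Then Conjecture 1.1 holds for every prime $p$, every level and every $Z$.*

This is a special case of a result whose hypothesis is local at $p$.

**Theorem 1.3** (§6.2). *Suppose that $\mu$ is nontrivial on exactly one $\mathbb Q_p$-simple factor of $G^{\rm ad}$, and that $(G_{\mathbb Q_p},\mu)$ is fully Hodge–Newton decomposable in the sense of* [GHN]. *Then Conjecture 1.1 holds.*

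**Corollary 1.4.** *Identify $\mathbb C$ with $\mathbb C_p$. Let $Z$ be a subvariety of dimension less than $19$ in a moduli space of polarized K3 surfaces. The K3 surfaces whose primitive rational Hodge structure is isometric to that of a member of $Z$ form a $p$-adically nowhere dense set.*

**Remark 1.5.**

1. Maulik and Poonen [MaP] proved that the Picard number in a family with good reduction jumps on a nowhere dense set. This applies to subvarieties carrying extra endomorphisms.
2. Fu [Fu1] proved that points with large monodromy are open and dense in certain residue discs, over a fixed discretely valued field. For arbitrary $Z$, Fu [Fu2] proved the conjecture for projective unitary Shimura varieties at places of Drinfeld uniformization, using the local result of [Fu3]. All points are basic there. Theorem 1.3 covers every Newton stratum and the locus of bad reduction.
3. We do not prove Conjecture 1.1 in general. In particular, Theorem 1.3 does not apply to Siegel varieties of genus at least $3$.

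**The idea of the proof.** Pull an equation of $Z$ back along a sequence of Hecke correspondences. This gives functions $f_i$ on the infinite-level tower $Y$ over a small ball. If $\mathrm{HO}(Z)$ were dense in the ball, Galois conjugation would let us choose the $f_i$ to be very small on sets whose tropicalizations become dense. We show that, on the contrary, some fixed region of radii contains no zeros of the $f_i$.

To do so, we realize the $f_i$ as specializations of one element of a Noetherian ring on which a compact $p$-adic group acts. The ring comes from deforming a $p$-divisible group of polynomial maps. This construction is modelled on the Hall–Petresco nilmanifolds of ergodic theory [HK]. The use of automorphisms of the closed fibre goes back to Chai's local stabilizer principle [Ch].

The valuations of the $f_i$ may involve several orders of magnitude. At each one, $f_i$ satisfies an approximate equation over nearly invariant functions, and Ax's theorem quantizes the slopes of those functions. This allows an induction on the order of magnitude.

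**Outline.** In §2 we describe $Y$. In §3 we study nearly invariant functions. In §4 we construct the Noetherian ring, and in §5 we study its stable ideals. The theorems are proved in §6. Appendix A contains the commutative algebra.

**Notation and conventions.** We write $C=\mathbb C_p$, $k=\overline{\mathbb F}_p$ and $W=W(k)$, and normalize $v(p)=1$. A *ball* is a closed polydisc with equal radii. Slopes are normalized so that $\mu_{p^\infty}$ has slope $1$.

We fix a nonprincipal ultrafilter on $\mathbb N$. Statements about sequences indexed by $i$ are meant for almost all $i$, and limits, $O(\cdot)$ and $o(\cdot)$ refer to this ultrafilter. We write $a\gtrsim b$ for $b=O(a)$. A *scale* is a sequence $\tau=(\tau_i)$ in $(0,1]$.

The hypotheses of Theorem 1.3 are in force through §6.2, where $n$ denotes $\dim S$.

## 2. The tower over a small ball

In this section we choose a ball over which the Hecke tower behaves like a polydisc.

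### 2.1. Degenerations and crystalline tensors

Choose a symplectic embedding of $G$ and a self-dual lattice. By Zarhin's trick, we can arrange that its $p$-adic completion $T_0\subset V$ is a representation of a parahoric model of $G_{\mathbb Q_p}$. Theorem 1.3 is insensitive to the level. We may therefore assume that $S$ is smooth and finite over the generic fibre of a Siegel moduli scheme $\mathcal A/W$ of level prime to $p$.

Let $S_\infty$ be the limit over all levels. The image of $y\in S_\infty(C)$ lies in $\mathrm{HO}(Z)$ if and only if $yg$ maps to $Z$ for some $g\in G(\mathbb A_f)$.

For $z\in S(C)$, the abelian variety $A_z$ is uniformized by a polarized $1$-motive whose semi-abelian part has good reduction. The valuations of its periods form a locally constant pairing $\beta_z$. Fix a homomorphism $\mathbb Q\to C^\times$, $r\mapsto p^r$. Dividing the periods by $p^{\beta_z}$ gives a $1$-motive $z^\circ$ over $\mathcal O_C$. Let $X_z$ be its $p$-divisible group. In the case of good reduction, $z^\circ=A_z$.

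We use the following facts about boundary charts [FC, Ch. IV], [MP, §4.1].

* **(D1)** The $1$-motive $z^\circ$ is functorial for isogenies and varies analytically with $z$. The groups $X_z$ and $A_z[p^\infty]$ have the same Tate module and Hodge–Tate filtration.
* **(D2)** The point $z^\circ$ lies on one of finitely many smooth moduli schemes $\mathcal M/W$ of polarized $1$-motives, for which the Serre–Tate theorem holds. The value at $z$ of a Siegel modular form over $W$ is given by one of finitely many Fourier–Jacobi series. These are power series whose coefficients are sections on $\mathcal M$, evaluated at $z^\circ$ and at positive powers of $p$ depending only on $\beta_z$.
* **(D3)** The generic fibre of $z^\circ$ lies on one of finitely many mixed Shimura varieties of Hodge type, finite over the generic fibre of $\mathcal M$. Its étale Hodge tensors are those of $A_z$.

Let $\mathcal S$ denote the normalization of $\mathcal M$ in such a mixed Shimura variety. Homomorphisms of shtukas extend from the generic fibre of a normal flat scheme [PR, Thm. 2.7.7]. Hence the étale tensors have crystalline realizations, which are Frobenius-invariant tensors of the isocrystal on the perfection of $\mathcal S_k$.

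A nonzero $\beta_z$ gives an element of slope $1$ in the Lie algebra. Thus points of bad reduction are never basic.

### 2.2. Slope filtrations

Our hypothesis has two consequences for a non-basic class $b\in B(G,\mu)$.

* **(HN1)** It is Hodge–Newton decomposable for the centralizer of its Newton point [NV].
* **(HN2)** Its affine Deligne–Lusztig varieties at parahoric level have dimension zero [GHN, Thm. B].

We recall the classification of $p$-divisible groups over the integers of an algebraically closed complete field $C'\supset C$ [SW1], [SW2]. They correspond to pairs $(T,\eta)$, where $\eta\subset T\otimes C'$ is the Hodge–Tate subspace. We write $X(T,\eta)$ for the group, and $\mathcal F\ell$ for the flag variety of $G$ in which $\eta$ lies.

Let $D$ be an isocrystal and $\mathcal E(D)$ its bundle on the Fargues–Fontaine curve. A $C'$-point of the Rapoport–Zink space of $D$ is a lattice $T\subset H^0(\mathcal E(D))$ such that $T\otimes\mathcal O\to\mathcal E(D)$ is a minuscule modification at $\infty$. An automorphism of $\mathcal E(D)$ that is the identity on the slope graded pieces does not change the reduction of this point.

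A point $y\in S_\infty(C')$ gives a modification $\Pi(y)\colon V\otimes\mathcal O\to\mathcal E(D)$ and a period $\eta(y)\in\mathcal F\ell(C')$.

**Lemma 2.1.** *There is a fractional cocharacter $\nu$ of $G_{\mathbb Q_p}$, with grading $V=\bigoplus V_\lambda$ and parabolic $P=MU$, such that:*

1. *$\Pi(y)$ matches the $V_{\ge\lambda}$ with the slope filtration of $\mathcal E(D)$;*
2. *$\eta(y)$ is graded and is fixed by $U$;*
3. *every lattice $T\in G(\mathbb Q_p)T_0$ equals $uT_1$, with $u\in U(\mathbb Q_p)$ and $T_1$ graded.*

*In particular, $X(T,\eta(y))$ is a direct sum of groups with isoclinic reduction. If $y$ is non-basic, its reduction lies in a fixed zero-dimensional subset of the Rapoport–Zink space.*

*Proof.* The slope filtration induces a parabolic reduction of the trivial $G$-bundle. Let $\chi$ be the determinant of the Lie algebra of the unipotent radical. The associated line bundle is a subbundle of the trivial bundle $\bigwedge^{\dim U}\mathfrak g\otimes\mathcal O$. Its degree is $\langle\chi,\nu-\mu'\rangle$, where $\nu$ is the Newton point and $\mu'$ is a cocharacter of the parabolic at $\infty$ that splits $\eta(y)$. By (HN1),
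$$\langle\chi,\mu'\rangle\le\langle\chi,\mu^{\rm dom}\rangle=\langle\chi,\nu\rangle .$$
A line subbundle of nonnegative degree in a trivial bundle is constant. So the reduction comes from a $\mathbb Q_p$-parabolic, and equality holds above. Equality means that $\mu'$ has nonnegative weights on $\operatorname{Lie}U$. This proves (1) and (2).

For (3), choose an apartment containing both $P$ and the facet of $T$. The lattice $T$ is graded for the corresponding split torus. The last assertion follows from (HN2), since specialization factors through the affine Deligne–Lusztig variety [PR, §3.3]. ∎

### 2.3. The choice of ball

Let $B\subset S$ be a small ball, and let $Y$ be a connected component of its preimage in $S_\infty$. The prime-to-$p$ tower is trivial over $B$, so $Y\to B$ is a torsor under a compact subgroup $\Gamma\subset G(\mathbb Q_p)$. By §2.1, $B$ is open in a local Shimura variety. We may take $D$ and $\nu$ to be constant on $Y$.

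Let $M_1$ be the product of the $\mathbb Q_p$-simple factors of $M^{\rm der}$ on which $\mu$ is noncentral. Let $J_b$ be the automorphism group of $D$ with its tensors, and let $J\subset J_b$ be the normal subgroup that is an inner form of $M_1$. Let $\mathcal F\ell_M$ be the $M$-orbit containing $\eta(Y)$.

The graded modification $\operatorname{gr}\Pi(y)$ is a point of a basic local Shimura variety for $M$. Its image in the zero-dimensional local Shimura variety of $M/M_1$ is constant. Hence $\Gamma\subset M_1U(\mathbb Q_p)$. By Lemma 2.1(2), the Hodge filtration lies in the open $P$-orbit, which is smooth over the flag variety of $M$. After shrinking $B$, we obtain the following picture.

* We have $B=B_M\times B_U$, and $Y$ is a $(\Gamma\cap U)$-torsor over $Y_M\times B_U$.
* Here $Y_M$ is a component of the restriction to $B_M$ of an $M_1(\mathbb Q_p)$-torsor $\mathcal Y_M$.
* By duality for basic towers [SW2, §23.3], $\eta\colon\mathcal Y_M\to\mathcal F\ell_M$ is a $J(\mathbb Q_p)$-torsor over an open subset.

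**Lemma 2.2.** *For every ball $B'\subset B_{C'}$, the monodromy of $Y$ over $B'$ is open in $M_1U(\mathbb Q_p)$. For balls $B'\subset B$ of a given radius, its index in $\Gamma$ is bounded.*

*Proof.* By duality, each component over $B'$ has Zariski dense image in $\mathcal F\ell_M$. The image of the geometric Sen map at $y$ is the nilradical of the stabilizer of $\eta(y)$ [RC, Thm. 5.2.5]. It lies in the $C'$-span of the Lie algebra of the monodromy.

The smallest $\mathbb Q_p$-subspace $\mathfrak h\subset\operatorname{Lie}(M_1U)$ whose span contains all these nilradicals is therefore $M$-stable. The cocharacter $\mu$ has no positive weight on the quotient by $\mathfrak h$. But $\mu$ has a positive weight on each simple factor of $\operatorname{Lie}M_1$. It also has one on each $\mathbb Q_p$-irreducible constituent of $\operatorname{Lie}U$, where its average weight is the positive weight of $\nu$. Thus the quotient is zero.

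Suppose the index tends to infinity along balls $B'_i$ of a fixed radius. Their centres define a point over the completed ultrapower of $C$. The monodromy of a slightly smaller ball about that point contains a normal uniform open subgroup $\Gamma_1$. Idempotents of a fixed finite layer over the $B_i'$ converge to idempotents over this ball. So the monodromy of $B_i'$ contains $\Gamma_1$ modulo its Frattini subgroup, and hence contains $\Gamma_1$. This is a contradiction. ∎

We will use a consequence of the Cartan decomposition:

> $(*)$ For every $m\in M(\mathbb Q_p)$ there is a minimal parabolic $Q_M\subset M_1$ such that $\operatorname{Ad}(m^{-1})$ is bounded on $\operatorname{Lie}Q_M$, by a constant independent of $m$.

When $B$ is identified with the unit ball, let $\zeta_{a,r}$ denote the Gauss point of the polydisc with centre $a$ and radii $p^{-r_1},\dots,p^{-r_n}$.

**Proposition 2.3.** *After shrinking $B$ and $Y$, there are $0<\epsilon<1$ and $y_0\in Y(C)$ with the following properties.*

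1. *$Y$ has exactly one point over $\zeta_{a,r}$, for all $a\in B(C)$ and $r\in[0,\epsilon)^n$.*
2. *For every minimal parabolic $Q_M\subset M_1$ there is a morphism $\mathsf q\colon Y\to Q_M$ with $\eta(y)=\mathsf q(y)\eta(y_0)$.*
3. *For every $T\in G(\mathbb Q_p)T_0$, the reduction of $X(T,\eta(y))$ in the Rapoport–Zink space is independent of $y\in Y$.*

*Proof.* (1) Among the balls of radius larger than a fixed small number, choose one over which $Y$ has the most components. This is possible by Lemma 2.2. Replace $B$ by it, and $Y$ by a component. Then $Y$ stays connected over every ball of relative radius greater than some $p^{-\epsilon}$. A finite layer with two points over $\zeta_{a,r}$ would be disconnected over a Berkovich neighbourhood of $\zeta_{a,r}$, and such a neighbourhood contains one of these balls. Properties (2) and (3) survive shrinking, so we can repeat this step at the end.

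(2) The group $\Gamma$ has finitely many orbits on the minimal parabolics, and each $Q_M$ has an open orbit in $\mathcal F\ell_M$. Since $\eta(Y)$ is Zariski dense, the unique Shilov point of $Y$ maps into all these open orbits. The points of $Y$ that fail to do so thus have closed image in $B$, missing the Gauss point. Shrink $B$ to avoid that image. The orbit maps are smooth and the set of minimal parabolics is compact. After shrinking again, we obtain the $\mathsf q$, uniformly as close to $1$ as we wish.

(3) In the non-basic case this follows from Lemma 2.1 and the connectedness of $Y$. Suppose $Y$ is basic. We use a descent by isogenies, in the spirit of [Far].

Let $S_\infty^\circ$ be the good reduction locus, a compact Berkovich space. Let $d(z)\in[0,1]$ be the valuation at $z$ of the ideal of the closed Newton stratum of $\mathcal A_k$ given by the basic polygon. The function $d$ is continuous, and positive exactly at the basic points.

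For $\delta>0$ and $t\in G(\mathbb Q_p)$ with $tT_0\supsetneq T_0$, consider the following condition on $z\in S^\circ_\infty$: modulo an element of valuation $>\delta$, the kernel of $X_z\to X_{zt}$ is the kernel of a power of Frobenius. It defines an open set $O(t,\delta)$, which is a union of fibres of $\eta$.

At a non-basic point, Lemma 2.1 writes $X_z=\bigoplus X_\lambda$, and the reductions of the $X_\lambda$ are isoclinic and descend to $k$. For sufficiently divisible $N$, the subgroup $\bigoplus X_\lambda[p^{N\lambda}]$ then reduces to $\ker\mathrm{Fr}^N$. So finitely many sets $O(t,\delta)$, with a common $\delta$, cover $\{d=0\}$. Let $\mathcal K$ be the union of their complement and $\{d\ge\delta\}$. It is a compact set of basic points.

A sufficiently small ball in $\mathcal F\ell(C)$ either meets $\eta(\mathcal K)$, or has its preimage inside a single $O(t,\delta)$. By duality and compactness, the reduction is constant on each component of the basic tower over a sufficiently small ball meeting $\eta(\mathcal K)$. By (2) and $(*)$, we can shrink $B$ so that, for every $g\in G(\mathbb Q_p)$, the set $\eta(Yg)=g^{-1}\eta(Y)$ lies in such a small ball.

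Now fix $g$. Either the reduction is constant on $Yg$, or $Yg\subset O(t,\delta)$ for some $t$. In the second case, the Dieudonné lattices on $Ygt$ are obtained from those on $Yg$ by a fixed power of Frobenius. It therefore suffices to treat $gt$. Since $d(zt)\ge\min(\delta,p\,d(z))$, we reach $\mathcal K$ after finitely many steps. ∎

### 2.4. Tropical functions

Fix $B$, $Y$ and $\epsilon$ as above, and put $\Sigma_0=(0,\epsilon)^n$. A *function on $Y$* is an analytic function on a finite layer.

Given a centre $a\in B(C)$, let $\operatorname{trop}(y)$ be the vector of valuations of the coordinates of $y-a$. For an open convex $\Sigma\subset\Sigma_0$, put $Y_\Sigma=\operatorname{trop}^{-1}(\Sigma)$. For a nonzero function $f$ on $Y_\Sigma$, let $\psi_f(r)$ be its valuation at the point over $\zeta_{a,r}$.

Proposition 2.3(1) and the characteristic polynomial of $f$ give the following properties.

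* $\psi_f$ is concave and piecewise affine, and $\psi_{ff'}=\psi_f+\psi_{f'}$.
* $v(f(y))\ge\psi_f(\operatorname{trop}y)$.
* $f$ has no zeros on $Y_\Sigma$ if and only if $\psi_f$ is affine on $\Sigma$. In that case the preceding inequality is an equality.

If $f$ is defined on all of $Y$, then $\psi_f(0)=\min_Yv(f)$.

## 3. Nearly invariant functions

In this section we show that approximate invariance quantizes the slopes of $\psi_f$.

We use Ax's theorem [Ax] in the following form. Let $L$ be a complete extension of $\mathbb Q_p$ and let $x\in\widehat{\overline L}$. If $v(\sigma x-x)\ge N$ for all $\sigma\in\operatorname{Gal}(\overline L/L)$, then $v(x-x')\ge N-2$ for some $x'\in L$.

**Lemma 3.1.** *Let $\phi$ be a section of $\widehat{\mathcal O}^+$ on a profinite étale cover of the unit ball. Suppose that it is constant modulo $p^N$ on each fibre. Then it is constant modulo $p^{N-2}$ over the concentric ball of radius $p^{-N}$.*

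*Proof.* Restrict to a line through the origin, and subtract a value of $\phi$ over the origin. Let $\psi(r)$ be the minimum of $v(\phi)$ over $\zeta_{0,r}$. This function is nonnegative, concave and nondecreasing, and it exceeds $N-2$ for large $r$. Where $\psi<N-2$, it is piecewise affine, and Ax's theorem gives $\psi(r)\in\mathbb Q+\mathbb Zr$. Its slopes there are thus positive integers. Hence $\psi(N)\ge N-2$. ∎

Let $\mathcal G'\subset J(\mathbb Q_p)\times U(\mathbb Q_p)$ be a compact open subgroup that preserves $Y$ and the preimage of each ball of radius $p^{-\epsilon}$. By Lemma 2.2, every sufficiently small subgroup does so.

**Lemma 3.2.** *There is an open subgroup $\Gamma'\subset\Gamma$ with the following property. Let $\phi$ be a function on the preimage of a ball of radius $p^{-\epsilon}$, with $v(\phi)\ge0$. If $\phi$ is $\mathcal G'$-invariant modulo $p^{10}$, then it is $\Gamma'$-invariant modulo $p^6$.*

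*Proof.* Let $y$ be a point with image $(m,w)\in Y_M\times B_U$. By quasi-compactness, all the neighbourhoods below can be taken of a size independent of $y$ and $\phi$.

Near $y$, the fibres of $Y\to Y_M\times B_U$ lie in $\mathcal G'$-orbits. Apply Lemma 3.1 in the $B_U$-direction. On a smaller neighbourhood, $\phi$ modulo $p^8$ then depends only on the image in $Y_M$. Small elements of $J(\mathbb Q_p)$ move points little, so this function of $m$ is invariant modulo $p^8$ under a fixed open subgroup of $J(\mathbb Q_p)$.

Near $y$, the part of $Y$ over $w$ is a profinite étale cover of a ball in $\mathcal F\ell_M$. Its fibres project into orbits of that subgroup. By Lemma 3.1 again, $\phi$ is constant modulo $p^6$ near $y$ in this part. This neighbourhood contains $y\gamma$ for all sufficiently small $\gamma\in\Gamma$. ∎

From now on we fix a sequence of centres $a_i\in B(C)$. For a sequence of functions $f=(f_i)$, we form $\psi_{f_i}$ using the centre $a_i$. The open sets $\Sigma$ are independent of $i$. To *shrink* $\Sigma$ means to replace it by a nonempty open convex subset.

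**Proposition 3.3.** *Let $\tau$ be a scale, and let $f$ be a sequence of functions on $Y_\Sigma$. Suppose that the slopes of $\psi_f$ are $O(\tau)$. Suppose also that $\psi_{\gamma f-f}-\psi_f\gtrsim\tau$ on $\Sigma$, for $\gamma$ in a finite set of topological generators of $\mathcal G'$.*

1. *After shrinking $\Sigma$, the $f_i$ have no zeros on $Y_\Sigma$.*
2. *If $\psi_f=o(\tau)$, then after shrinking $\Sigma$ there are constants $c_i\in C$ with $\psi_{f-c}\gtrsim\tau$.*

*Proof.* If $v(x)>0$, then $v((1+x)^p-1)\ge\min(p\,v(x),v(x)+1)$. So we can choose $m_i$, with $p^{-m}$ comparable to $\tau$, such that $\phi=f^{p^m}$ satisfies $\psi_{\gamma\phi-\phi}\ge\psi_\phi+10$.

The slopes of $\psi_\phi$ are bounded. Near any given point of $\Sigma$, we may therefore rescale $\phi$ so that $0\le\psi_\phi\le1$. By Lemma 3.2, $\phi$ is $\Gamma'$-invariant modulo $p^6$ there. Put $e=[\Gamma:\Gamma']$. Ax's theorem gives
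$$\psi_\phi(r)\in\mathbb Q+\tfrac1e(\mathbb Zr_1+\dots+\mathbb Zr_n).$$
The slopes of $\psi_\phi$ thus lie in a finite subset of $\frac1e\mathbb Z^n$ independent of $i$. Its break locus lies in a bounded number of hyperplanes. Any small open set away from their limits satisfies (1).

For (2), let $c_i$ be a value of $f_i$ over a rational point $r_0\in\Sigma$. The function $\psi_{f-c}$ is concave and at least $-o(\tau)$. Suppose it is $o(\tau)$ at $r_0$. Then its values and slopes near $r_0$ are $o(\tau)$. The argument above applies to $f-c$, and shows that each of its slopes is zero or comparable to $\tau$. So they all vanish, contradicting the fact that $f-c$ has a zero. Hence $\psi_{f-c}\gtrsim\tau$ at $r_0$, and by concavity near $r_0$. ∎

## 4. A Noetherian model for the Hecke translates

In this section we fix a sequence $g_i\in G(\mathbb A_f)$, and we package the maps $y\mapsto yg_i$ into one equivariant family. Write $T_i=g_{i,p}T_0=u_iT_{1,i}$ as in Lemma 2.1.

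### 4.1. The group

The $T_{1,i}$ lie in finitely many $M(\mathbb Q_p)$-orbits. We may multiply $g_i$ on the left by an element of $\Gamma$, since this only composes with a deck transformation. By $(*)$, we can thus assume that there is a fixed minimal parabolic $Q_M\subset M_1$, an open subgroup of which stabilizes all the $T_{1,i}$. Put $Q=Q_MU$, and write $q\mapsto\bar q$ for the projection to $Q_M$.

The subbundle of $\mathcal End(\mathcal E(D))$ attached to $\operatorname{Lie}U$ has positive slopes, so it is globally generated. Choose a finite-dimensional, graded, $J$-stable $\mathbb Q_p$-Lie algebra of sections that generates it at $\infty$. Let $\mathbf N$ be the corresponding unipotent group. The group
$$\mathbf G=(\mathbf N\rtimes J)\times Q$$
acts on modifications by $(\delta j,q)\cdot\Pi=\delta j\,\Pi\,q^{-1}$.

Choose a small compact open subgroup $\mathcal G=(\Delta\rtimes J_0)\times Q_0$ with two properties: it preserves $Y$ and the preimage of each ball of radius $p^{-\epsilon}$, and $\bar Q_0$ stabilizes the $T_{1,i}$. Then $\mathcal G$ fixes the points over the $\zeta_{a,r}$. We take $\mathcal G'=J_0\times(Q_0\cap U)$.

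### 4.2. A $p$-divisible group of polynomial maps

An element $\gamma=(\delta_1j,q_1)\in\mathbf G$ acts on functions on $\mathbf N\times Q$ through the substitution
$$(\delta,q)\mapsto(\delta',q')=(j^{-1}\delta\delta_1j,\ q_1^{-1}q).$$

Choose an increasing family of finite-dimensional spaces $\mathcal O_\lambda$ of regular functions on $\mathbf N\times Q$, stable under these substitutions. We require that $\mathcal O_0=\mathbb Q_p$ and $\mathcal O_\lambda\mathcal O_{\lambda'}\subset\mathcal O_{\lambda+\lambda'}$. For $\lambda>0$, we require that $\mathcal O_\lambda$ contain the coefficients of $\delta$, and those of $qu\bar q^{-1}$ for all $u\in U$. Powers of one large space will do.

Let $\mathcal O^\circ_\lambda$ be the lattice of functions that are integral on $\Delta\times Q_0$. Put
$$\mathbb V=\bigoplus V_\lambda\otimes\mathcal O_\lambda,\qquad \mathbb D=\bigoplus D_\lambda\otimes\mathcal O_\lambda,\qquad \mathbb T_i=\bigoplus (T_{1,i})_\lambda\otimes\mathcal O_\lambda^\circ .$$
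We regard their elements as maps on $\mathbf N\times Q$. Define representations $\rho$ on $\mathbb D$ and $\rho'$ on $\mathbb V$ by
$$(\rho(\gamma)\phi)(\delta,q)=j\,\phi(\delta',q'),\qquad(\rho'(\gamma)\phi)(\delta,q)=\bar q_1\,\phi(\delta',q').$$
Define $\mathbf\Pi_i(y)\colon\mathbb V\otimes\mathcal O\to\mathcal E(\mathbb D)$ by
$$(\mathbf\Pi_i(y)\phi)(\delta,q)=\delta\,\Pi(y)\,qu_i\bar q^{-1}\,\phi(\delta,q).$$
Direct substitution gives
$$\mathbf\Pi_i(\gamma y)=\rho(\gamma)\,\mathbf\Pi_i(y)\,\rho'(\gamma)^{-1}.\tag{4.1}$$
This is a polynomial identity in $\gamma$ and $\Pi$. The representations $\rho$ and $\rho'$ are independent of $i$, and $\rho'(\mathcal G)$ preserves $\mathbb T_i$.

Since $U$ fixes $\eta(y)$, the map $\mathbf\Pi_i(y)$ is $\operatorname{gr}\Pi(y)\otimes1$ followed by an automorphism of $\mathcal E(\mathbb D)$ that is the identity on the graded pieces. So $\mathbf\Pi_i(y)\mathbb T_i$ defines a $p$-divisible group $\mathbb X_i(y)$. It depends on $y$ through a finite layer of $Y$.

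Let $\bar X_i=\bigoplus\bar X_{i,\lambda}$ be the reduction of $X_{yg_i}$. It is constant by Proposition 2.3(3). Then $\mathbb X_i(y)$ is a deformation of $\bigoplus\bar X_{i,\lambda}\otimes\mathcal O^\circ_\lambda$, and by (4.1) it depends $\mathcal G$-equivariantly on $y$. Evaluation at $(1,1)$ is a split epimorphism on the reductions. It lifts to a homomorphism $\mathbb X_i(y)\to X_{yg_i}$, since it carries $\mathbf\Pi_i(y)\mathbb T_i$ onto $\Pi(y)T_i$.

### 4.3. The ring

By Proposition 2.3(3), the reduction $\bar z_i\in\mathcal S(k)$ of $(yg_i)^\circ$ is independent of $y$. The functions vanishing at almost all $\bar z_i$ define an integral subscheme of $\mathcal S_k$. Let $R$ be the absolute integral closure of the coordinate ring of a small affine open subset of it. Extend the $\bar z_i$ to homomorphisms $e_i\colon R\to k$. Each nonzero element of $R$ has nonzero image under almost all $e_i$.

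The $p$-divisible group $X_R$ has constant Newton polygon, so its isocrystal is constant over $R$. Identify it with $D$, compatibly with the crystalline tensors. At $e_i$, this identification differs from the framing of $\bar X_i$ by some $j_i\in J_b(\mathbb Q_p)$.

The group $J_0$ preserves $Y$, so it acts on $\bar X_i$. Thus $j_iJ_0j_i^{-1}$ stabilizes a lattice at bounded distance from a fixed lattice of $D$. It follows that the $\operatorname{Ad}(j_i)$ are bounded in $\operatorname{Aut}(\operatorname{Lie}J)$. They therefore lie in a single coset of the open subgroup $\operatorname{Ad}(J_0)$.

We now change the identification over $R$ by a constant, and precompose $y\mapsto yg_i$ with an element of $J_0$ depending on $i$. This affects none of the functions $\psi_f$. After these changes, $j_i$ centralizes $J$.

The slope projectors and the elements of $J_0$ are endomorphisms of $X_R$, because they are so at the dense set of points $e_i$. Hence $\mathcal G$ acts through $\rho$ on
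$$\mathbb X_R=\bigoplus X_{R,\lambda}\otimes\mathcal O^\circ_\lambda,$$
and this action specializes at $e_i$ to that of §4.2. After localizing $R$, the deformation ring of $\mathbb X_R$ is $W(R)[[t]]$. Adjoin $\mathcal G$-invariant variables $x$ for the powers of $p$ in (D2), and put
$$A=\varinjlim_{0\ne h\in R}W(R[1/h])[[t,x]].$$
This is a Noetherian local ring by Lemma A.1.

Through $e_i$ and $\mathbb X_i$, each element of $A$ defines a sequence of functions on $Y$ bounded by $1$. This assignment is $\mathcal G$-equivariant. Given a finite tuple $c$ of sequences in $\mathcal O_C$, we write $A[c]$ for the polynomial ring whose variables are evaluated at $c$. Let $A^+$ be the union of all the $A[c]$.

**Lemma 4.1.** *Let $F$ be a Siegel modular form with coefficients in $C$. Up to units on $Y$, the sequence $y\mapsto F(yg_i)$ is given by an element of $A^+$.*

*Proof.* Consider deformations of $\mathbb X_R$ together with deformations of the polarized $1$-motive, subject to the condition that evaluation $\mathbb X_R\to X_R$ lifts. Evaluation is a split epimorphism. By Grothendieck–Messing and Serre–Tate theory, this functor is therefore a closed formal subscheme of $\operatorname{Spf}W(R)[[t]]$, after localizing $R$. It contains all the $\mathbb X_i(y)$. Lift the Fourier–Jacobi coefficients from this subscheme to $W(R)[[t]]$, and write $F$ as a $C$-linear combination of forms over $W$. ∎

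## 5. Stable ideals

In this section, $I$ is a $\mathcal G$-stable ideal of some $A[c]$. We prove that $I$ has many approximate invariants, and that its size is almost constant on $Y$.

### 5.1. Invariants modulo a prime

**Proposition 5.1.** *Let $\mathfrak p\ni p$ be a $\mathcal G$-stable prime of $A[c]$, with residue field $\kappa$. Put $E=I\otimes\kappa$. Then $\operatorname{Sym}E$ is integral over the $\kappa$-algebra generated by its homogeneous $\mathcal G$-invariants.*

*Proof.* Let $\widetilde{\mathcal G}$ be the group of pairs consisting of an element of $\mathcal G$ and an extension of its action to $\bar\kappa$. It acts semilinearly on the fibre $\mathbb X_{\bar\kappa}$ of the universal deformation. Let $k_1\subset\bar\kappa$ be the algebraically closed field of elements with finite orbit.

We first descend $\mathbb X_{\bar\kappa}$ to $k_1$. Consider the reduced Rapoport–Zink space over $k$ with the same Newton polygon. Its $\bar\kappa$-points whose group is isomorphic to $\mathbb X_{\bar\kappa}$ form one orbit of the group of self-quasi-isogenies. This orbit is $\widetilde{\mathcal G}$-stable, and it meets each quasi-compact subscheme in a finite set. Its points are therefore defined over $k_1$, and $\mathbb X_{\bar\kappa}\simeq X_1\otimes_{k_1}\bar\kappa$.

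A finite-index subgroup of $\widetilde{\mathcal G}$ fixes the coordinates of such a point. On $\mathbb X_{\bar\kappa}$, this subgroup acts by its natural action on $\bar\kappa$, composed with elements of the profinite group $\operatorname{Aut}(X_1)$.

The variables $t,x,c$ form a $p$-basis of $A[c]/p$. So Taylor expansion gives a flat map
$$A[c]_{\mathfrak p}\to\widetilde A=W(\bar\kappa)[[w]],$$
which pro-represents the lifts of $A[c]\to\bar\kappa$. In particular it is equivariant. By openness of versality, $\widetilde A$ is the deformation ring of $\mathbb X_{\bar\kappa}$ with invariant variables adjoined. Take the remaining coordinates from the deformation ring of $X_1$. The group $\operatorname{Aut}(X_1)$ acts on each $\widetilde A/\mathfrak m^N$ through a finite quotient. Hence a finite-index subgroup $\widetilde{\mathcal G}_N$ fixes all the coordinates $w$ modulo $\mathfrak m^N$.

By Artin–Rees, choose $N$ with $I\widetilde A\cap\mathfrak m^N\subset\mathfrak mI\widetilde A$. Expand elements of $\widetilde A/\mathfrak m^N$ in the monomials $p^aw^\alpha$, with Teichmüller coefficients. The image of $I\widetilde A$ has a unique generating set in reduced echelon form, which is therefore fixed by $\widetilde{\mathcal G}_N$. By flatness, $E\otimes\bar\kappa=I\widetilde A/\mathfrak mI\widetilde A$. So this space is spanned by vectors with finite orbits.

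Such a vector is integral over the symmetric functions of its orbit. These lie in $\operatorname{Sym}E\otimes\kappa^{\rm perf}$, so suitable $p$-power powers of them are invariants in $\operatorname{Sym}E$. ∎

### 5.2. Bounded oscillation

Write $v(I_i(y))$ for the least valuation at $y$ of a fixed finite set of generators of $I$.

**Proposition 5.2.** *There is a constant $c_0$ such that $v(I_i(y'))\ge v(I_i(y))-c_0$ for all $y,y'\in Y(C)$.*

*Proof.* *Step 1: transporting the periods.* Let $Y'\to Y$ be a connected affinoid perfectoid profinite étale cover. Lift the map $\mathsf q$ of Proposition 2.3(2) to $Q_M(\mathbb B_{\rm dR}^+(Y'))$. Then $\Pi(y)\,\mathsf q\,\Pi(y_0)^{-1}$ preserves $D\otimes\mathbb B_{\rm dR}^+$, and it lies in the form of $M_1U$ acting on $D$. By the choice of $\mathbf N$, it lifts to $(\mathbf N\rtimes J)(\mathbb B^+_{\rm dR}(Y'))$.

By (4.1), we obtain $\gamma\in\mathbf G(\mathbb B^+_{\rm dR}(Y'))$, independent of $i$, such that
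$$\mathbf\Pi_i(y)=\rho(\gamma(y))\,\mathbf\Pi_i(y_0)\,\rho'(\gamma(y))^{-1}.\tag{5.1}$$
Let $\bar\gamma\colon Y'\to\mathbf G_C$ be the reduction of $\gamma$ modulo $(\xi)=\ker\theta$. It carries the Hodge filtration of $\mathbb X_i(y_0)$ to that of $\mathbb X_i(y)$.

*Step 2: transporting the lattices.* Consider a $p$-divisible group over $\mathcal O_C$, with Tate module $T$ and Dieudonné module $\mathbb M$ over $A_{\rm cris}$. Put $\Xi=\mathbb M\otimes B^+_{\rm dR}$, and let $\Lambda=\theta(\mathbb M)$ be its de Rham lattice. The comparison map $T\otimes A_{\rm cris}\to\mathbb M$ is injective, with cokernel killed by the cyclotomic period [Fal, Thm. 7]. Reducing modulo $\xi^2$ shows that, up to a fixed power of $p$, the lattice $\Lambda$ is the image in $\Xi/\xi\Xi$ of
$$\Xi\cap\bigl(\xi^{-1}T\otimes A_{\rm inf}+\xi\,T\otimes B^+_{\rm dR}\bigr).$$

Since $\mathcal G$ is Zariski dense in $\mathbf G$, the operators $\rho'(\gamma)^{\pm1}$ are finite $\mathbb B^+_{\rm dR}(Y')$-linear combinations of elements of $\rho'(\mathcal G)$. They thus preserve $\mathbb T_i\otimes A_{\rm inf}/\xi^2$ up to a power of $p$ independent of $i$ and $y$. By (5.1), $\bar\gamma(y)$ matches the de Rham lattices at $y_0$ and $y$, up to a fixed power of $p$.

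Let $\mathfrak D_i$ be the space with coordinates $t,x,c$, and let $z_i\colon Y\to\mathfrak D_i$ be our map. Let $\pi$ be the étale period map on $\mathfrak D_i$, which also records $x$ and $c$. By Grothendieck–Messing theory, $\pi$ identifies small balls in $\mathfrak D_i$ with small balls for the de Rham lattice. Hence $\bar\gamma(y')\bar\gamma(y)^{-1}$ induces an open embedding $\Phi$ of the ball of radius $p^{-e}$ about $z_i(y)$ into $\mathfrak D_i$. It sends $z_i(y)$ to $z_i(y')$, and $e$ is independent of $i$, $y$ and $y'$.

*Step 3: transporting the ideal.* Since $I_i$ is $\mathcal G$-stable, it is stable under the vector fields of $\operatorname{Lie}\mathbf G$. Fix a point $z$ of the ball above, and consider
$$\{(h,z')\in\mathbf G_C\times\mathfrak D_i:\ \pi(z')=h\pi(z)\}.$$
This space is étale over $\mathbf G_C$. At each of its points, $h$ identifies the formal germs of $\mathfrak D_i$ at $z$ and $z'$. By stability under the vector fields, the pullback of $I_i$ to the germ at $z$ is constant on each connected component. As $y'$ varies in the connected space $Y'$, the points $(\bar\gamma(y')\bar\gamma(y)^{-1},\Phi(z))$ stay in the component of $(1,z)$. Hence $\Phi^*I_i=I_i$ at every point.

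If no $c_0$ existed, we could choose sequences $y_i,y_i'$ along which the inequality fails by an unbounded amount. Apply Lemma A.2 to the pullbacks under $\Phi$ of the generators of $I$, treating $pc$ as further power series variables. This gives a contradiction. ∎

## 6. Proof of the main theorems

### 6.1. Zero-free regions

Call $f\in A^+$ *tame* if every $\Sigma$ can be shrunk so that the $f_i$ have no zeros on $Y_\Sigma$.

Fix $r_*\in\Sigma_0$, and define the *order* of $f$ to be the sequence $\operatorname{ord}f=\psi_f(r_*)$. The function $\psi_f$ is nonnegative and concave. On compact subsets of $\Sigma_0$, its values are therefore comparable to $\operatorname{ord}f$, and its slopes are $O(\operatorname{ord}f)$.

For a scale $\tau$, the elements of order $\gtrsim\tau$ form a $\mathcal G$-stable prime ideal $\mathfrak p_\tau$, which contains $p$.

**Lemma 6.1.** *Suppose that every element of $A^+$ of order $o(\tau)$ is tame. Let $f\in A^+$ have $f_i\ne0$, and suppose that the slopes of $\psi_f$ are locally $O(\tau)$. Then $f$ is tame.*

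*Proof.* Say $f\in A[c]$, and put $\mathfrak p=\mathfrak p_\tau\cap A[c]$. Let $I$ be the ideal generated by the $\mathcal G$-translates of $f$. Every element of $I$ has $\psi\ge\psi_f$.

By Proposition 5.1, there are $d\ge1$ and elements $E_1,\dots,E_s\in I^d_{\mathfrak p}$ that are $\mathcal G$-invariant modulo $\mathfrak pI^d_{\mathfrak p}$ and satisfy
$$h f^{de}+\sum_{l=1}^eP_l(E_1,\dots,E_s)\,f^{d(e-l)}\in\mathfrak pI^{de}_{\mathfrak p}.\tag{6.1}$$
Here $h\notin\mathfrak p$, and $P_l$ is a form of degree $l$ over $A[c]$.

Only finitely many denominators occur in (6.1) and in the invariance relations for generators of $\mathcal G'$. They have order $o(\tau)$, so they are tame. Shrink the given $\Sigma$ so that none of them has a zero on $Y_\Sigma$.

Each $\psi_{E_j}$ is now concave and at least $d\psi_f-o(\tau)$. So $(\psi_{E_j}-d\psi_f)/\tau$ converges locally uniformly, either to $\infty$ or to a nonnegative continuous function. After shrinking $\Sigma$, each difference $\psi_{E_j}-d\psi_f$ is either $\gtrsim\tau$ throughout or $o(\tau)$ throughout. We absorb the $E_j$ of the first kind into the error term of (6.1). Some $E_j$ of the second kind remains, say $E_1$, since otherwise (6.1) would give $h\in\mathfrak p$.

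Apply Proposition 3.3 and shrink $\Sigma$ again. The remaining $E_j$ have no zeros, and each $E_j/E_1$ is constant up to an error with $\psi\gtrsim\tau$. Put $u=f^d/E_1$, so that $\psi_u=o(\tau)$. Divide (6.1) by $E_1^e$, and multiply by a constant of valuation $o(\tau)$. We obtain $b_0,\dots,b_e\in A^+$, with $\operatorname{ord}b_0=o(\tau)$, such that
$$\psi_{\,b_0u^e+\dots+b_e}\gtrsim\tau .$$
Let $m$ be the last index with $\operatorname{ord}b_m=o(\tau)$. Discard the later terms and divide by $u^{e-m}$. This gives
$$\psi_{\,b_0u^m+\dots+b_m}\gtrsim\tau.\tag{6.2}$$

The element $b_m$ is tame. After shrinking $\Sigma$, its valuation is therefore $o(\tau)$ at every point of $Y_\Sigma$. At a zero of $u$, this would contradict (6.2). So $f$ has no zeros on $Y_\Sigma$. ∎

**Lemma 6.2.** *Every element of $A^+$ of order $o(1)$ is tame.*

*Proof.* Consider the orders of elements of the maximal ideal of $A$ that are $O(1)$. Inequivalent orders give distinct primes in a chain. So, up to comparability, they form a finite list $\tau_1,\dots,\tau_s=1$, with $\tau_j=o(\tau_{j+1})$. We show by induction on $j$ that elements of $A^+$ of order $o(\tau_j)$ are tame.

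Each element of $A^+$ is congruent to a constant modulo $\mathfrak p_{\tau_1}$. This settles $j=1$.

Assume the claim for $j$. By Lemma 6.1, all elements of order $O(\tau_j)$ are tame. Put $\tau=\tau_{j+1}$ and $\kappa=\operatorname{Frac}(A/(\mathfrak p_\tau\cap A))$. Every element of $A\smallsetminus\mathfrak p_\tau$ has order $O(\tau_j)$.

Let $f=\sum c_l\phi_l$ have order $o(\tau)$, where $\phi_l\in A$ and the $c_l$ are constants. Renumber so that $\phi_1,\dots,\phi_m$ form a basis of the span of the $\phi_l$ over $\kappa^{\mathcal G}$. Lift to fractions the coefficients expressing the other $\phi_l$ in this basis. Their denominators are tame. By Proposition 3.3(2), after shrinking $\Sigma$, the fractions are constant up to errors with $\psi\gtrsim\tau$. Hence $\psi_f=\psi_{c'f'}$ on $\Sigma$, where $c'$ is a constant and
$$f'=\sum_{l\le m}c_l'\phi_l,\qquad\min_l v(c'_l)=0 .$$

By Artin's lemma, there are $\gamma_1,\dots,\gamma_m\in\mathcal G$ with $\det(\gamma_a\phi_l)\notin\mathfrak p_\tau$. Since all the $\gamma_af'$ have the same order, Cramer's rule gives
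$$\operatorname{ord}f'\le\operatorname{ord}\det(\gamma_a\phi_l)=O(\tau_j).$$
So $f'$ is tame, and $\psi_f$ is affine after shrinking $\Sigma$. ∎

**Theorem 6.3.** *Let $F$ be a Siegel modular form that does not vanish identically on any component of $S$. Let $a_i\in B(C)$ and $g_i\in G(\mathbb A_f)$ be arbitrary. Put $f_i(y)=F(yg_i)$, using any trivialization of the Hodge bundle on $Y$. Then there are a nonempty open $\Sigma\subset\Sigma_0$ and a constant $c_0$ such that, for almost all $i$,*
$$v(f_i(y))\le\min_Yv(f_i)+c_0\qquad\text{for all }y\in Y_\Sigma .$$

*Proof.* Units on $Y$ have constant valuation. By Lemma 4.1, we may therefore assume that $f\in A[c]$.

Apply Proposition 5.2 to the ideal generated by the translates of $f$. As $\mathcal G$ fixes the points over the $\zeta_{a_i,r}$, we get
$$\psi_f(0)\le\psi_f(r)\le\psi_f(0)+c_0 .$$
So the slopes of $\psi_f$ are locally $O(1)$. By Lemma 6.2, and Lemma 6.1 with $\tau=1$, the element $f$ is tame. On a zero-free $Y_\Sigma$ we have $v(f_i(y))=\psi_{f_i}(\operatorname{trop}y)$, which gives the bound. ∎

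### 6.2. Proof of Theorem 1.3

Suppose that $\mathrm{HO}(Z)$ is dense in some ball. Shrink it to a ball $B$ as in Proposition 2.3. Since the Hodge bundle is ample, there is a form $F$ that vanishes on $Z$ but on no component of $S$.

Choose a finite extension $K$ of $W[1/p]$ over which $B$, its coordinates and a trivialization of the Hodge bundle on $B$ are defined. We transport this trivialization along isogenies to define the functions $F(yg)$.

Let $L/K$ be the field of definition of a point of $Y$ over the origin. Then $\operatorname{Gal}(\overline K/L)$ acts on $Y$ and commutes with the Hecke action. The field $L$ contains $\mu_{p^\infty}$. The group $\operatorname{Gal}(L/K)$ is a closed subgroup of the product of a compact $p$-adic Lie group and a virtually procyclic group.

*Conjugating the form.* Write $F=\sum_{l=1}^ms_lF_l$, where the $F_l$ are defined over $\widehat L$ and the $s_l\in C$ are linearly independent over $\widehat L$. By the Ax–Sen–Tate theorem and Artin's lemma, $\det(\sigma_as_l)\neq0$ for suitable $\sigma_1,\dots,\sigma_m\in\operatorname{Gal}(\overline K/L)$. Galois conjugation preserves $\min_Yv$. Cramer's rule therefore gives a constant $c_1$, independent of $g$, with
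$$\min_Yv(F_l(yg))\ge\min_Yv(F(yg))-c_1 .$$
Let $H_i\subset\operatorname{Gal}(\overline K/L)$ be the open subgroup fixing all the $s_l$ modulo $p^i$. If $F(yg)=0$ and $\sigma\in H_i$, then $\sigma F$ vanishes at $\sigma(y)g$. Hence
$$v\bigl(F(\sigma(y)g)\bigr)\ge\min_Yv(F(\,\cdot\,g))+i-c_1.\tag{6.3}$$

*Choosing the centres.* Let $r^{(1)},r^{(2)},\dots$ be a dense sequence in $\Sigma_0$, where $r^{(j)}$ is the valuation vector of some $w_j\in L^n$.

Every finite extension of $K$ has infinitely many independent characters of order $p$, because its residue field is infinite. Every open subgroup of $\operatorname{Gal}(L/K)$ is topologically finitely generated. So $H_i$ has independent characters $\chi_1,\dots,\chi_i\colon H_i\to\mathbb F_p$. Consider the cocycle
$$H_i\to(\mathcal O_C/p)^n,\qquad\sigma\mapsto\sum_{j\le i}\chi_j(\sigma)w_j .$$
It is a multiple of another cocycle by an element of $\mathfrak m_L$. By Tate's theorem [Ta, §3.2], $H^1(H_i,\mathcal O_C/p)$ is killed by $\mathfrak m_L$. So the cocycle is the coboundary of some $a_i\in\mathcal O_C^n=B(C)$.

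Only $a_i$ modulo $p$ matters, so by density we may take $a_i\in\mathrm{HO}(Z)$. There are then $g_i$ and a point $y_i\in Y$ over $a_i$ with $F(y_ig_i)=0$.

*Conclusion.* Apply Theorem 6.3 to these $a_i$ and $g_i$, and choose $j$ with $r^{(j)}\in\Sigma$. For $i\ge j$, take $\sigma_i\in H_i$ on which $\chi_j$ is $1$ and the other characters vanish. Then $\sigma_ia_i-a_i\equiv w_j\pmod p$, so $\sigma_i(y_i)\in Y_\Sigma$. For large $i$, inequality (6.3) contradicts Theorem 6.3. ∎

### 6.3. Proofs of Theorem 1.2 and Corollary 1.4

In both cases of Theorem 1.2 the hermitian domain is irreducible. So $\mu$ is nontrivial on exactly one $\mathbb Q_p$-simple factor, which belongs to a $p$-adic place of the totally real field.

In the orthogonal case, and in the unitary case at a nonsplit place, $\mu$ has weights $(1,0,\dots,0,-1)$ on the underlying quadratic space. Newton polygons have integral break points. A non-basic one therefore has slopes $(1/h,0,-1/h)$, with the outer slopes of multiplicity $h$. In the split unitary case the weights are $(1,0,\dots,0)$ up to duality, and the slopes are $(1/h,0)$.

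In every case the break points lie on the Hodge polygon. So the datum is fully Hodge–Newton decomposable, and Theorem 1.3 applies. ∎

For Corollary 1.4, the period map embeds the coarse moduli space as an open subset of a Shimura variety for $\mathrm{SO}(19,2)$. The rank $21$ is odd, so points with isometric rational Hodge structures lie in one Hecke orbit. The $\mathrm{GSpin}$ Shimura variety is finite and surjective over this one, and $\mathrm{GSpin}(\mathbb A_f)\to\mathrm{SO}(\mathbb A_f)$ is surjective. Now apply Theorem 1.2. ∎

## Appendix A. Power series over a generic point

Let $R$ and $e_i\colon R\to k$ be as in §4.3. Put
$$A_N=\varinjlim_{h\ne0}W(R[1/h])[[x_1,\dots,x_N]].$$

**Lemma A.1.** *The ring $A_N$ is local and Noetherian.*

*Proof.* An element outside $(p,x)$ becomes a unit after enlarging $h$, so $A_N$ is local. The ring $A_0$ is a discrete valuation ring. For $N>0$ we use Rückert's argument. After dividing by a power of $p$, a nonzero ideal contains an element that is nonzero modulo $p$. After a change of variables and an enlargement of $h$, this element is regular in $x_N$. By Weierstrass division, the quotient by it is finite over $A_{N-1}$. We conclude by induction. ∎

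**Lemma A.2.** *Let $I\subset A_N$ be an ideal, with specializations $I_i\subset W[[x]]$, and let $z_i\in\mathfrak m_C^N$. Let $\phi_i$ be analytic functions bounded by $1$ on the balls of a fixed radius $p^{-e}<1$ about the $z_i$. Suppose that $\phi_i$ lies in $I_i$ locally at every point. Then*
$$v(\phi_i(z_i))\ge v(I_i(z_i))-O(1).$$

*Proof.* Let $\mathfrak q$ be the prime of elements whose valuation at $z_i$ tends to infinity. It does not contain $p$. By Weierstrass preparation, after a change of variables, $O=A_N/\mathfrak q$ is a finite extension of some $A_d$. Choose a nonzero $a\in A_d$ such that $O[1/a]$ is free and étale over $A_d[1/a]$. Then $v(a(z_i))=O(1)$. By Hensel's lemma, there are zeros $z_i^\circ$ of $\mathfrak q_i$ with $v(z_i-z_i^\circ)\to\infty$.

Consider the Taylor expansion $A_N\to O[[w]]$. Order the monomials in $w$ by positive, rationally independent weights. Choose a standard basis $\Theta_1,\dots,\Theta_s$ of the ideal generated by $I$ in $\operatorname{Frac}(O)[[w]]$, consisting of $O[w]$-linear combinations of generators of $I$. Enlarge $a$ so that their leading coefficients are units in $O[1/a]$.

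The standard basis property is expressed by finitely many identities of power series. All their coefficients lie in one finite free algebra over $W(R[1/h])[[x_1,\dots,x_d]][1/a]$, for a single $h$. So these identities specialize. For almost all $i$, the $\Theta_j$ thus give a standard basis of the formal germ of $I_i$ at $z_i^\circ$.

The specialized $\Theta_j$ have integral coefficients, and their leading coefficients have bounded valuation. Their leading monomials therefore dominate on a weighted polydisc about $z_i^\circ$ whose radii are independent of $i$. Apply the Grauert–Hironaka division theorem [Gr] on this polydisc. The remainder vanishes, since $\phi_i$ lies in the ideal. We obtain $\phi_i=\sum q_{ij}\Theta_j$, with the $q_{ij}$ bounded independently of $i$.

The polydisc contains $z_i$, and $v(\Theta_j(z_i))\ge v(I_i(z_i))$. Evaluating at $z_i$ proves the lemma. ∎

## References

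[Ax] J. Ax, *Zeros of polynomials over local fields—the Galois action*, J. Algebra 15 (1970).

[Ch] C.-L. Chai, *Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli*, Invent. Math. 121 (1995).

[Fal] G. Faltings, *Integral crystalline cohomology over very ramified valuation rings*, J. Amer. Math. Soc. 12 (1999).

[Far] L. Fargues, *Théorie de la réduction pour les groupes $p$-divisibles*, preprint, 2019.

[FC] G. Faltings and C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[Fu1] Y. Fu, *Towards the $p$-adic nowhere density conjecture of Hecke orbits*, arXiv:2506.06932.

[Fu2] Y. Fu, *Hecke orbits on globally Drinfeld-uniformized Shimura varieties are $p$-adically nowhere dense*, arXiv:2610.28869.

[Fu3] Y. Fu, *A rigid analytic curve can have a dense $p$-adic orbit*, arXiv:2610.12759.

[GHN] U. Görtz, X. He and S. Nie, *Fully Hodge–Newton decomposable Shimura varieties*, Peking Math. J. 2 (2019).

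[Gr] H. Grauert, *Über die Deformation isolierter Singularitäten analytischer Mengen*, Invent. Math. 15 (1972).

[HK] B. Host and B. Kra, *Nilpotent structures in ergodic theory*, Amer. Math. Soc., 2018.

[MaP] D. Maulik and B. Poonen, *Néron–Severi groups under specialization*, Duke Math. J. 161 (2012).

[MP] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[NV] K. H. Nguyen and E. Viehmann, *A Harder–Narasimhan stratification of the $B_{\rm dR}^+$-Grassmannian*, Compos. Math. 159 (2023).

[PR] G. Pappas and M. Rapoport, *$p$-adic shtukas and the theory of global and local Shimura varieties*, Camb. J. Math. 12 (2024).

[RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.

[SW1] P. Scholze and J. Weinstein, *Moduli of $p$-divisible groups*, Camb. J. Math. 1 (2013).

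[SW2] P. Scholze and J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Princeton Univ. Press, 2020.

[Ta] J. Tate, *$p$-divisible groups*, in Proceedings of a Conference on Local Fields, Springer, 1967.
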